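\documentclass[reqno]{amsart}
\usepackage{amssymb}
\usepackage{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{assumption}[theorem]{Assumption}

\def\bR{\mathbb{R}}
\def\bH{\mathbb{H}}
\def\cA{\mathcal{A}}
\def\cH{\mathcal{H}}
\def\cM{\mathcal{M}}
\def\cP{\mathcal{P}}
\def\cT{\mathcal{T}}
\def\ep{\varepsilon}
\newcommand{\Div}{\operatorname{div}}

\begin{document}
\title[The sharp range of $p$ for parabolic systems]{Parabolic systems in divergence form with variably partially measurable coefficients: the sharp range of exponents}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We find the exact range of $p$ in which second order parabolic systems in divergence form are solvable in $\cH^1_p$ when the leading coefficients have no regularity in time and in any number of spatial directions. These directions may vary from one small cylinder to another through bi-Lipschitz maps, and small mean oscillation is required in the remaining ones. If the block of coefficients belonging to the rough directions has distortion at most $K$, solvability holds for $|1/p-1/2|<1/(2K)$, and in general for no other $p$. The case $K=1$ contains the theorem of Dong and Kim on variably partially BMO coefficients. When all directions are rough, we obtain a parabolic version of Astala's theorem for systems in every dimension: gradients of weak solutions belong locally to weak $L_{2K/(K-1)}$. As an application, we identify the endpoints of the solvability interval in one space dimension, which were left open by Dong and Li.
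\end{abstract}

\maketitle

\section{Introduction}

This paper is about the unique solvability in Sobolev spaces of divergence type parabolic systems whose leading coefficients are merely measurable in time and in some, or all, of the spatial directions. The rough directions need to be chosen only locally. For such systems solvability cannot hold for every $p\in(1,\infty)$, and our purpose is to determine exactly for which $p$ it does.

Solvability for every $p$ is known when the coefficients are rough in essentially one variable. Krylov \cite{Kr07} treated coefficients which are measurable in $t$ and have small mean oscillation in $x$. Coefficients measurable in one spatial variable were considered by Kim and Krylov \cite{KK07}, and Krylov \cite{Kr09} allowed this variable to change from ball to ball by means of diffeomorphisms. For parabolic systems in divergence form, the theory of these \emph{variably partially BMO} coefficients is due to Dong and Kim \cite[Theorem 2.2]{DK}. They assume that on each small cylinder the coefficients are close in the mean to a function $\bar A(\psi_1(x))$, where $\psi$ is a $C^{1,1}$ diffeomorphism. In \cite{DK2}, with a fixed direction, they allow all the coefficients except $A^{11}$ to be measurable in $(t,x_1)$. Higher order systems and weighted spaces are treated in \cite{DK3,DK4}. In all of these results $A^{11}$ has small mean oscillation either in $t$ or in $x_1$.

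With no regularity at all, estimates hold for $p$ close to $2$; see \cite{Me,GS,ABES}. Let the eigenvalues of a symmetric coefficient matrix lie in $[K^{-1},K]$. For elliptic equations in the plane, the critical exponents are $2K/(K\pm1)$, by Astala's theorem \cite{As} and \cite{LN,AIS,AFS}. The problem in higher dimensions is discussed in \cite{IS}. Very recently, following Guerra \cite{Gu}, Agazzi et al.\ \cite{A+} proved Iwaniec's conjecture on the norm of the Beurling--Ahlfors transform, and announced consequences for elliptic equations in all dimensions. For parabolic equations, to our knowledge, the critical exponents have not been identified even in one space dimension. There Krylov \cite{Kr16} gave counterexamples for $p\notin[3/2,3]$. Dong and Li \cite{DL} showed that the estimates fail at $p=2K/(K\pm1)$ and hold for $|p-2|<c/K$ with a small absolute constant $c$. They left the optimal endpoints open.

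We prove solvability in the whole interval
\begin{equation}\label{range}
\Big|\frac1p-\frac12\Big|<\frac1{2K},\qquad\text{that is,}\qquad \frac{2K}{K+1}<p<\frac{2K}{K-1},
\end{equation}
for systems in every dimension. Here $K$ measures only the block of coefficients that belongs to the rough directions. The other entries may be as irregular in time and in these directions, and their size does not affect the range. If there is one rough direction, $K$ measures only the distance of $A^{11}$ from scalar products $b(t)\rho(x_1)$. Our main result, Theorem \ref{main}, contains \cite[Theorem 2.2]{DK} when $K=1$. Even in that case it is more general, since the $C^{1,1}$ diffeomorphisms are replaced by bi-Lipschitz maps whose Jacobians have small mean oscillation. In \cite{DK} Lipschitz maps are admitted only for elliptic systems. For measurable coefficients we also obtain an explicit constant and weak type estimates at both endpoints. The example in \cite{DL} shows that \eqref{range} cannot be enlarged.

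The key step is an inequality for level sets, Proposition \ref{level}. Its integrand goes back to Burkholder \cite{Bu} and \v Sver\'ak; see \cite{BM}. The idea of the proof is taken from \cite{A+}, where a scalar function is projected in $L_2$ onto the functions with gradient bounded by a given number. Three additional points are needed here. First, the comparison with cones in \cite{A+} is specific to scalar functions. We penalize the constraint instead, and use the regularity of the Lagrange multiplier to treat vector-valued functions. Second, the truncation is performed at each time separately. It is the gradient of a convex functional, so the time derivative makes no contribution. Third, in one dimension we truncate the flux $\rho Du$ rather than $Du$, which accommodates an arbitrary measurable factor $\rho(x_1)$.

Gradients are no longer bounded for our model systems, so the mean oscillation estimates of \cite{DK} are not available. We retain from \cite{DK} the use of tangential derivatives, and combine it with a real variable argument in the manner of \cite{CP,AM}. The rough Jacobian in front of $u_t$ is handled with half-order time derivatives, using a device of Kaplan \cite{Ka}.

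The main results are stated in Section \ref{sec2}. Section \ref{sec3} contains the level set inequality and its global consequences, and Section \ref{sec4} the interior estimates. Theorem \ref{main} is proved in Section \ref{sec5}. In Section \ref{sec6} we discuss optimality and give an application to non-divergence form equations.

\section{Notation and main results}\label{sec2}

We consider the system
\begin{equation}\label{system}
\cP u-\lambda u=\Div g+f
\end{equation}
for a function $u$ with values in $\bR^m$, where
$$
\cP u=\cP_Au+D_\alpha(B^\alpha u)+\hat B^\alpha D_\alpha u+Cu,\qquad
\cP_Au=-u_t+D_\alpha(A^{\alpha\beta}D_\beta u).
$$
The coefficients are real $m\times m$ matrices, measurable on $\bR^{d+1}$, and repeated indices are summed.

\subsection{Notation and function spaces}
We regard $Du$ and $g$ as vectors in $\bR^{md}$ with the Euclidean norm, and $A=(A^{\alpha\beta})$ as an $md\times md$ matrix with the operator norm. Set $\bR^{d+1}_T=(-\infty,T)\times\bR^d$. Our cylinders are two-sided:
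$$
Q_r(t,x)=(t-r^2,t+r^2)\times B_r(x),\qquad Q_r=Q_r(0,0).
$$
The average of $f$ over $Q$ is $(f)_Q$. We write $\|\cdot\|_p$ for the $L_p$ norm over the whole space, $p'=p/(p-1)$, and
$$
\|f\|_{p,\infty}=\sup_{s>0}s\,|\{|f|>s\}|^{1/p},\qquad
\|f\|_{p,1}=\int_0^\infty|\{|f|>s\}|^{1/p}\,ds .
$$
The space $\bH^{-1}_p$ consists of the distributions $\Div g+f$ with $f,g\in L_p$, normed by the infimum of $\|g\|_{L_p}+\|f\|_{L_p}$. We write $u\in\cH^1_p$ if $u,Du\in L_p$ and $u_t\in\bH^{-1}_p$. A weak solution in a cylinder $Q$ is a solution in the sense of distributions with $u,Du\in L_2(Q)$.

Let $K\ge1$. A square matrix $M$ \emph{has distortion at most $K$} if
\begin{equation}\label{dist}
|M\xi-\xi|\le\frac{K-1}{K+1}\,|M\xi+\xi|\quad\text{for all }\xi,
\end{equation}
or equivalently $|\xi|^2+|M\xi|^2\le(K+K^{-1})M\xi\cdot\xi$. This implies $|M|\le K$ and $M\xi\cdot\xi\ge K^{-1}|\xi|^2$. For symmetric $M$ it says that the eigenvalues lie in $[K^{-1},K]$. Since \eqref{dist} is a bound for the norm of $(M-I)(M+I)^{-1}$, it is preserved by transposition. We put $p_K=2K/(K-1)$, with $p_1=\infty$.

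\subsection{Main results}
Throughout, $\delta\in(0,1]$ and $\Lambda\ge1$ are constants such that
\begin{equation}\label{ell}
A\xi\cdot\xi\ge\delta|\xi|^2,\qquad |A|\le\delta^{-1},
\end{equation}
and $|B^\alpha|,|\hat B^\alpha|,|C|\le\Lambda$. Any matrix satisfying \eqref{ell} has distortion at most $2\delta^{-3}$.

For $k\ge1$, let $\cM^k_K$ be the set of measurable $mk\times mk$ matrix functions $M$ on $\bR\times\bR^k$ which satisfy \eqref{ell} and for which
$$
\frac{M(t,x)}{b(t)\rho(x)}\quad\text{has distortion at most $K$ a.e.}
$$
Here $b$ and $\rho$ are some measurable scalar functions with values in $[\delta,\delta^{-1}]$, and we require $\rho\equiv1$ if $k\ge2$.

Let $\cA_K$ be the set of measurable $md\times md$ matrix functions $\bar A$ satisfying \eqref{ell} with the following property. For some $k\in\{1,\dots,d\}$, $\bar A$ depends only on $(t,y_1,\dots,y_k)$, and its \emph{block} $M=(\bar A^{\alpha\beta})_{\alpha,\beta\le k}$ is of one of two types:
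\begin{itemize}
\item[(a)] $M\in\cM^k_K$;
\item[(b)] $k=1$, and $M$ depends on only one of the variables $t$, $y_1$.
\end{itemize}

Let $\Psi$ be the set of bijections $\psi$ of $\bR^d$ such that $\psi$ and $\psi^{-1}$ are Lipschitz with constant $\delta^{-1}$. For $\psi\in\Psi$ set
$$
A_\psi^{ij}=D_\alpha\psi_i\,A^{\alpha\beta}D_\beta\psi_j,\qquad J_\psi=|\det D\psi|.
$$

\begin{assumption}[$K,\gamma$]\label{assump}
There is $R_0\in(0,1]$ such that to each cylinder $Q$ of radius at most $R_0$ there correspond $\bar A\in\cA_K$ and $\psi\in\Psi$ with
$$
\int_Q\Big(|A_\psi(t,x)-\bar A(t,\psi(x))|+|J_\psi(x)-(J_\psi)_Q|\Big)\,dx\,dt\le\gamma|Q|.
$$
\end{assumption}

The number $k$ and the type of the block may depend on $Q$.

\begin{theorem}\label{main}
Let $K\ge1$, let $p$ satisfy \eqref{range}, and let $T\in(-\infty,\infty]$. There are positive constants $\gamma$ and $N$ depending only on $d,m,p,\delta,K$, and a constant $\lambda_0\ge1$ depending also on $R_0$ and $\Lambda$, such that the following holds under Assumption \ref{assump} $(K,\gamma)$. For any $\lambda\ge\lambda_0$ and $f,g\in L_p(\bR^{d+1}_T)$, the system \eqref{system} has a unique solution $u\in\cH^1_p(\bR^{d+1}_T)$, and
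\begin{equation}\label{mainest}
\lambda\|u\|_{L_p}+\sqrt\lambda\|Du\|_{L_p}+\|u_t\|_{\bH^{-1}_p}\le N\sqrt\lambda\|g\|_{L_p}+N\|f\|_{L_p},
\end{equation}
where the norms are taken over $\bR^{d+1}_T$.
\end{theorem}

The next theorem concerns coefficients with no regularity in any variable. The constants in (i) and (ii) do not depend on $d$ or $m$.

\begin{theorem}\label{meas}
Suppose that $A(t,x)$ has distortion at most $K$ a.e. Let $\lambda>0$, $g\in L_2(\bR^{d+1})$, and let $u\in\cH^1_2(\bR^{d+1})$ solve $\cP_Au-\lambda u=\Div g$.

\noindent(i) If $p$ satisfies \eqref{range}, then
$$
\|Du\|_p\le\Big(\frac1K-\Big|1-\frac2p\Big|\Big)^{-1}\|g\|_p .
$$
(ii) If $K>1$ and $p=2K/(K\pm1)$, then $\|Du\|_{p,\infty}\le N(K)\|g\|_{p,1}$.

\noindent(iii) If $K>1$, then every weak solution $v$ of $\cP_Av=0$ in $Q_2$ satisfies
$$
\|1_{Q_1}Dv\|_{p_K,\infty}\le N(d,m,K)\|Dv\|_{L_2(Q_2)}.
$$
\end{theorem}

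The following converse is a consequence of the example of Dong and Li \cite{DL}.

\begin{theorem}\label{sharp}
Let $d,m\ge1$, $K>1$, and suppose that $p\in(1,\infty)$ does not satisfy \eqref{range}. Then there is a diagonal $A=A(t,x_1)$ with entries in $[K^{-1},K]$ such that the conclusion of Theorem \ref{main}, with $\cP=\cP_A$ and $T=\infty$, fails for every $\lambda>0$ and every $N$.
\end{theorem}

Such an $A$ satisfies Assumption \ref{assump} $(K,0)$ with $\delta=K^{-1}$ and $\psi(x)=x$.

\begin{remark}
Theorem \ref{main} with $K=1$ covers all $p\in(1,\infty)$ and implies \cite[Theorem 2.2]{DK}. Indeed, suppose that $A$ is within $\gamma$ in the mean of $\bar A_0(\psi_1(x))$ on a cylinder of radius $r$ with spatial center $x_0$, where $\psi$ is a $C^{1,1}$ diffeomorphism as in \cite{DK}. Then
$$
\bar A^{ij}(y_1)=D_\alpha\psi_i(x_0)\bar A_0^{\alpha\beta}(y_1)D_\beta\psi_j(x_0)
$$
has a block of type (b), with a smaller $\delta$, and the inequality in Assumption \ref{assump} holds with $N(\gamma+r)$ in place of $\gamma$. It remains to decrease $R_0$. The use of one-sided cylinders in \cite{DK} changes only the constants.
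\end{remark}

\begin{remark}
The Cauchy problem on $(0,T)\times\bR^d$, $T<\infty$, with zero initial data is uniquely solvable in the same range. To see this, multiply $u$ by $e^{-\lambda_0t}$ and extend the data by zero to $t<0$. The solution given by Theorem \ref{main} vanishes for $t<0$ by uniqueness in $\bR^{d+1}_0$.
\end{remark}

\begin{remark}
We do not optimize $\gamma$. Nor do we claim the range \eqref{range} when the scalar factor $b(t)\rho(x)$ is replaced by a matrix-valued one; this is why blocks of type (b) are listed separately.
\end{remark}

\section{Estimates of level sets}\label{sec3}

In this section the space dimension is $k$, and $b$, $\rho$ are as in the definition of $\cM^k_K$. We first record some standard facts; see, for instance, \cite{Kr07,DK}.

\begin{lemma}\label{std}
Let $M$ satisfy \eqref{ell}.

\noindent(i) For $\lambda>0$ and $f,g\in L_2$, there is a unique $u\in\cH^1_2(\bR^{k+1})$ with $\cP_Mu-\lambda u=\Div g+f$. We have
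$$
\|Du\|_2+\sqrt\lambda\|u\|_2\le N(\delta)(\|g\|_2+\lambda^{-1/2}\|f\|_2).
$$
If $f$ and $g$ vanish for $t<S$, so does $u$.

\noindent(ii) If $\lambda>0$, $r<R$, and $u$ is a weak solution of this system in $Q_R$, then
$$
\int_{Q_r}\big(|Du|^2+\lambda|u|^2\big)\le N\int_{Q_R}\big((R-r)^{-2}|u|^2+|g|^2+\lambda^{-1}|f|^2\big).
$$
The same holds for $\lambda=0$ and $f=0$, without the last term.

\noindent(iii) If $u$ is a weak solution of $\cP_Mu=\Div g+f$ in $Q_R$, then
$$
\|u-(u)_{Q_R}\|_{L_2(Q_R)}\le NR\,\big\||Du|+|g|+R|f|\big\|_{L_2(Q_R)}.
$$
\end{lemma}

If $u$ is as in (i) and $u^*\in\cH^1_2$ solves the adjoint system
$$
u^*_t+\Div(M^{\rm tr}Du^*)-\lambda u^*=\Div g^*+f^*,
$$
then
\begin{equation}\label{dual}
\int(g^*\cdot Du-f^*\cdot u)\,dx\,dt=\int(g\cdot Du^*-f\cdot u^*)\,dx\,dt .
\end{equation}
After reversing time, the adjoint system has coefficients $M^{\rm tr}(-t,x)$. All the classes of Section \ref{sec2}, as well as Assumption \ref{assump}, are invariant under this operation.

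The next lemma is a penalized, vector-valued version of the projection lemma in \cite{A+}. Fix $s,n>0$ and set $\Phi(z)=\frac n2(|z|-s)_+^2$ for $z\in\bR^{mk}$.

\begin{lemma}\label{trunc}
For $v\in W^1_2(\bR^k)$, the functional
$$
I_v(w)=\int_{\bR^k}\Big(\frac12|w-v|^2+\rho^{-1}\Phi(\rho Dw)\Big)\,dx
$$
has a unique minimizer $w=\cT v$ in $W^1_2(\bR^k)$. The map $\cT$ does not increase $L_2$ distances, $\cT0=0$, and
\begin{gather}
Dw=Dv\quad\text{a.e.\ on }\{|\rho Dw|\le s\},\label{t1}\\
\int\rho Dw\cdot D(v-w)\,dx\ge0,\qquad\int w\cdot(v-w)\,dx\ge0,\label{t2}\\
\int\rho^{-1}(|\rho Dw|-s)_+^2\,dx\le n^{-1}\|v\|_2^2.\label{t3}
\end{gather}
\end{lemma}

\begin{proof}
For $\ep\in[0,1]$ put $\Phi_\ep(z)=\Phi(z)+\frac\ep2|z|^2$. This function is convex, and its gradient $\Phi_\ep'$ is Lipschitz with constant $n+1$. Hence
\begin{equation}\label{coco}
(\Phi_\ep'(z)-\Phi_\ep'(\bar z))\cdot(z-\bar z)\ge(n+1)^{-1}|\Phi_\ep'(z)-\Phi_\ep'(\bar z)|^2 .
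\end{equation}
For $\ep>0$ the functional with $\Phi_\ep$ in place of $\Phi$ is coercive on $W^1_2$. Its minimizer $w_\ep$ satisfies $\|w_\ep-v\|_2\le\|v\|_2$ and
\begin{equation}\label{EL}
w_\ep-v=\Div F_\ep,\qquad F_\ep=\Phi_\ep'(z_\ep),\quad z_\ep=\rho Dw_\ep .
\end{equation}
We claim that $F_\ep\in W^1_2$ and
\begin{equation}\label{key}
\int\rho Dw_\ep\cdot D(v-w_\ep)\,dx\ge(n+1)^{-1}\|DF_\ep\|_2^2 .
\end{equation}
If $\rho\equiv1$, apply a difference quotient $\Delta$ in a coordinate direction to \eqref{EL} and test with $\Delta w_\ep$. By \eqref{coco},
$$
\int\Delta w_\ep\cdot\Delta(v-w_\ep)\,dx=\int\Delta F_\ep\cdot\Delta z_\ep\,dx\ge(n+1)^{-1}\|\Delta F_\ep\|_2^2,
$$
and \eqref{key} follows in the limit. If $k=1$, then $F_\ep\in W^1_2$ by \eqref{EL}. Since $\Phi_\ep'$ has a Lipschitz inverse, also $z_\ep\in W^1_2$. The left-hand side of \eqref{key} then equals $\int Dz_\ep\cdot DF_\ep\,dx$, and \eqref{coco} gives the claim.

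By \eqref{key}, $\int\rho|Dw_\ep|^2\le\int\rho|Dv|^2$, and both $w_\ep$ and $F_\ep$ are bounded in $W^1_2$. Let $w$ be a weak limit of $w_\ep$ along a sequence $\ep\to0$. By lower semicontinuity, $w$ minimizes $I_v$ and satisfies the first inequality in \eqref{t2}. The minimizer is unique by strict convexity, and
\begin{equation}\label{EL0}
w-v=\Div F,\qquad F=\Phi'(z),\quad z=\rho Dw .
\end{equation}
Subtract \eqref{EL0} from \eqref{EL} and test with $w_\ep-w$. We get
$$
\int\rho^{-1}(\Phi'(z_\ep)-\Phi'(z))\cdot(z_\ep-z)\,dx\le\ep\int\rho^{-1}|z_\ep||z_\ep-z|\,dx\to0 .
$$
By \eqref{coco}, $F_\ep\to F$ in $L_2$. Therefore $F\in W^1_2$.

The gradient of a Sobolev function vanishes a.e.\ on its zero set. On $\{|z|\le s\}$ we have $F=0$. Thus, a.e.\ on this set, $w-v=\Div F=0$, and in turn $D(w-v)=0$. This is \eqref{t1}. The contraction property and the second inequality in \eqref{t2} follow from \eqref{EL0} and the monotonicity of $\Phi'$. Finally, \eqref{t3} follows from $I_v(w)\le I_v(0)$.
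\end{proof}

In the rest of the section $d\mu=b(t)\rho(x)^{-1}\,dx\,dt$. The following proposition is the main step of the paper.

\begin{proposition}\label{level}
Let $\lambda\ge0$, $u\in\cH^1_2(\bR^{k+1})$, $\sigma\in L_2(\bR^{k+1})$, and $u_t+\lambda u=\Div(b\sigma)$. Set $\xi=\rho Du$ and
$$
h=\tfrac12\big(|\xi+\sigma|+|\xi-\sigma|\big),\qquad \ell=\tfrac12\big(|\xi+\sigma|-|\xi-\sigma|\big).
$$
Then for every $s>0$,
\begin{equation}\label{levelineq}
\int_{\bR^{k+1}}(h-s)_+(\ell-s)\,d\mu\le0 .
\end{equation}
\end{proposition}

\begin{proof}
Let $w(t)=\cT u(t)$ and $z=\rho Dw$. By Lemma \ref{trunc}, $w\in L_2(\bR;W^1_2(\bR^k))$. Denote the spatial pairing by $\langle\cdot,\cdot\rangle$. We first show that
\begin{equation}\label{time}
\int_\bR\langle u_t,w\rangle\,dt=0 .
\end{equation}
For $v\in W^1_2(\bR^k)$ put
$$
\mathcal G(v)=\tfrac12\|v\|_2^2-I_v(\cT v)=\max_{\bar w\in W^1_2}\big(\langle v,\bar w\rangle-I_0(\bar w)\big).
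$$
Then $0\le\mathcal G(v)\le\frac12\|v\|_2^2$ and $\mathcal G(\bar v)\ge\mathcal G(v)+\langle\bar v-v,\cT v\rangle$. So for every $\tau\in\bR$,
$$
\int_\bR\langle u(t+\tau)-u(t),w(t)\rangle\,dt\le\int_\bR\big(\mathcal G(u(t+\tau))-\mathcal G(u(t))\big)\,dt=0 .
$$
The difference quotients of $u$ in time converge to $u_t$ in $L_2(\bR;W^{-1}_2)$. Dividing by $\tau$ and letting $\tau\to0$ from both sides, we obtain \eqref{time}.

Now test the equation with $u-w$. We have $\int\langle u_t,u\rangle\,dt=0$, and $\langle u,u-w\rangle\ge0$ by \eqref{t2}. Together with \eqref{time}, this gives $\int\sigma\cdot(\xi-z)\,d\mu\le0$. By \eqref{t2} again, $\int z\cdot(\xi-z)\,d\mu\ge0$. Hence
\begin{equation}\label{prod}
\int(\xi-z)\cdot(\sigma-z)\,d\mu\le0 .
\end{equation}

At a fixed point $(t,x)$, let $H(r)=(h-r)_+(\ell-r)$ for $r\ge0$. Note that
$$
|\ell|\le h,\qquad \ell\le|\xi|\le h,\qquad \xi\cdot\sigma=h\ell,\qquad|\xi+\sigma|=h+\ell .
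$$
In particular, $H$ is Lipschitz with constant $2h$. We claim that a.e.
\begin{equation}\label{point}
H(s)\le(\xi-z)\cdot(\sigma-z)+2h(|z|-s)_+ .
\end{equation}
Where $|z|\le s$, we have $z=\xi$ by \eqref{t1}. The right-hand side is then zero, while $\ell\le|\xi|\le s$ gives $H(s)\le0$. Where $|z|>s$,
\begin{align*}
(\xi-z)\cdot(\sigma-z)&\ge h\ell-|z|(h+\ell)+|z|^2=(h-|z|)(\ell-|z|)\\
&\ge H(|z|)\ge H(s)-2h(|z|-s).
\end{align*}
This proves \eqref{point}. By \eqref{prod}, \eqref{point}, and \eqref{t3}, the integral in \eqref{levelineq} is at most $N(\delta)n^{-1/2}\|h\|_2\|u\|_2$. It remains to let $n\to\infty$.
\end{proof}

\begin{proposition}\label{global}
Let $M\in\cM^k_K$, $\lambda>0$, $g\in L_2$, and let $u\in\cH^1_2(\bR^{k+1})$ solve $\cP_Mu-\lambda u=\Div g$. If $2<p<p_K$, then
\begin{equation}\label{strong}
\Big(\frac1K-1+\frac2p\Big)\|\rho Du\|_{L_p(\mu)}\le\|g/b\|_{L_p(\mu)} .
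\end{equation}
If $K>1$ and $b=\rho=1$, then $\|Du\|_{p_K,\infty}\le N(K)\|g\|_{p_K,1}$.
\end{proposition}

\begin{proof}
We use Proposition \ref{level} with $\sigma=(b\rho)^{-1}M\xi-g/b$. Write $G=|g|/b$ and $\kappa=(K-1)/(K+1)$. By \eqref{dist},
$$
h-\ell=|\xi-\sigma|\le\kappa|\xi+\sigma|+(1+\kappa)G=\kappa(h+\ell)+(1+\kappa)G,
$$
that is, $\ell\ge h/K-G$. Let $\varphi(s)=\int(h-s)_+^2\,d\mu$. This is a bounded $C^1$ function on $(0,\infty)$ with $\varphi'(s)=-2\int(h-s)_+\,d\mu$. From \eqref{levelineq} we obtain
$$
\varphi(s)+\frac{K-1}2\,s\varphi'(s)\le K\int(h-s)_+G\,d\mu .
$$
For $p>2$ and $S<\infty$, multiply by $s^{p-3}$ and integrate over $(0,S)$:
\begin{equation}\label{ode}
\Big(1-\frac{(K-1)(p-2)}2\Big)\int_0^Ss^{p-3}\varphi(s)\,ds+\frac{K-1}2S^{p-2}\varphi(S)\le K\int G\,\Theta_S\,d\mu,
\end{equation}
where $\Theta_S=\int_0^Ss^{p-3}(h-s)_+\,ds$.

Let $p<p_K$, so that the first coefficient in \eqref{ode} is positive. We may assume $G\in L_p$. Put $h_S=\min(h,S)$ and $X_S=\int h^2h_S^{p-2}\,d\mu<\infty$. Since
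$$
\int_0^Ss^{p-3}(h-s)_+^2\,ds\ge N^{-1}h^2h_S^{p-2},\qquad\Theta_S\le Nhh_S^{p-2},
$$
\eqref{ode} and H\"older's inequality give $X_S\le N\|G\|_{L_p(\mu)}X_S^{1-1/p}$. Thus $h\in L_p$. Now drop the second term in \eqref{ode}, let $S\to\infty$, and use
\begin{align*}
\int_0^\infty s^{p-3}(h-s)_+^2\,ds&=\frac{2h^p}{p(p-1)(p-2)},\\
\int_0^\infty s^{p-3}(h-s)_+\,ds&=\frac{h^{p-1}}{(p-1)(p-2)} .
\end{align*}
We find
$$
\frac{2K-(K-1)p}{Kp}\int h^p\,d\mu\le\int Gh^{p-1}\,d\mu .
$$
As $|\xi|\le h$, this implies \eqref{strong}.

Next let $p=p_K$ and $b=\rho=1$. The first term in \eqref{ode} vanishes, and $\Theta_S$ increases with $S$. Hence
$$
W:=\sup_{0<s\le S}s^{p-2}\varphi(s)\le N\int G\,\Theta_S\,dx\,dt,\qquad W<\infty .
$$
Let $E$ be a set of finite measure and $s\le S$. By the Cauchy--Schwarz inequality and by $(h-s)_+\le(h-s/2)_+^2/(2s)$,
$$
s^{p-3}\int_E(h-s)_+\le N\min\big(|E|^{1/2}W^{1/2}s^{p/2-2},\,Ws^{-2}\big).
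$$
Integrating in $s$ and splitting at $s=(W/|E|)^{1/p}$, we get $\int_E\Theta_S\le N|E|^{1/p}W^{1-1/p}$. Take $E=\{G>\tau\}$ and integrate in $\tau$. This yields $W\le N\|g\|_{p,1}W^{1-1/p}$. Since $s^p|\{h>2s\}|\le s^{p-2}\varphi(s)$ and $S$ is arbitrary, the proposition is proved.
\end{proof}

\begin{proof}[Proof of Theorem \ref{meas} (i) and (ii)]
For $p>2$, use Proposition \ref{global} with $k=d$ and $b=\rho=1$. For $p=2$, test the system with $u$. For $p<2$, use \eqref{dual} with $f=f^*=0$ and the estimate for the adjoint system with exponent $p'$. At the lower endpoint, take $g^*=1_EDu/|Du|$ with $E=\{|Du|>s\}$. Then
$$
s|E|\le N\|g\|_{p,1}\|Du^*\|_{p',\infty}\le N\|g\|_{p,1}|E|^{1/p'},
$$
which is the required estimate.
\end{proof}

\section{Interior estimates}\label{sec4}

In the first two lemmas, $M$ is a block of type (a) or (b) in $k$ spatial variables.

\begin{lemma}\label{block}
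Let $2\le q<p_K$ and $g\in L_2\cap L_q$. If $u\in\cH^1_2(\bR^{k+1})$ solves $\cP_Mu-u=\Div g$, then $\|Du\|_q\le N(k,m,\delta,K,q)\|g\|_q$.
\end{lemma}

\begin{proof}
For type (a), this is contained in Proposition \ref{global} and Lemma \ref{std}. For type (b) we use the following known result in one space dimension. If $M=M(x)$ or $M=M(t)$ satisfies \eqref{ell}, $1<q<\infty$, and $u\in\cH^1_q(\bR^2)$ solves $\cP_Mu-\lambda u=\Div g+f$, then \eqref{mainest} holds with $q$ in place of $p$, provided $\lambda\ge\lambda_0(m,\delta,q)$. See \cite[Theorem 2.2]{DK} for the first case and \cite{DK2} for both. By scaling, we get the a priori estimate for $\lambda=1$. It holds uniformly for the matrices $\theta M+(1-\theta)I$, $\theta\in[0,1]$. The method of continuity in $\cH^1_2\cap\cH^1_q$ then shows that the $\cH^1_2$ solution belongs to $\cH^1_q$.
\end{proof}

\begin{lemma}\label{local}
Let $2\le r\le q<\infty$, $1/r-1/q<1/(k+2)$, and $0<R'<R$. Let $u$ be a weak solution of $\cP_Mu=\Div g+f$ in $Q_R\subset\bR^{k+1}$, and put
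$$
Y=\big\||u|+|Du|+|g|+|f|\big\|_{L_r(Q_R)} .
$$
Then
\begin{equation}\label{loc1}
\|u\|_{L_q(Q_{R'})}\le NY .
\end{equation}
If in addition $q<p_K$, then
\begin{equation}\label{loc2}
\|Du\|_{L_q(Q_{R'})}\le NY+N\|g\|_{L_q(Q_R)} .
\end{equation}
Here $N=N(k,m,\delta,K,r,q,R,R')$.
\end{lemma}

\begin{proof}
Take $\zeta\in C_0^\infty(Q_R)$ equal to $1$ on $Q_{R'}$. Then $v=\zeta u$ solves $\cP_Mv-v=\Div g^1+f^1$ in $\bR^{k+1}$, where
\begin{align*}
g^1_\alpha&=\zeta g_\alpha+M^{\alpha\beta}uD_\beta\zeta,\\
f^1&=\zeta f-g_\alpha D_\alpha\zeta+D_\alpha\zeta\,M^{\alpha\beta}D_\beta u-(\zeta_t+\zeta)u .
\end{align*}
Let $\Gamma$ be the fundamental solution of $\partial_t-\Delta+1$. Both $\Gamma$ and $D\Gamma$ belong to $L_\theta(\bR^{k+1})$ for $1\le\theta<(k+2)/(k+1)$. By Young's inequality, convolution with either of them maps $L_r$ to $L_q$. Since
$$
v_t-\Delta v+v=\Div\big((M-I)Dv-g^1\big)-f^1,
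$$
we obtain \eqref{loc1}. Next, $v^1=-\Gamma*f^1$ belongs to $\cH^1_2$ and satisfies $\|Dv^1\|_2+\|Dv^1\|_q\le NY$. Moreover,
\begin{equation}\label{split}
\cP_M(v-v^1)-(v-v^1)=\Div\big(g^1-(M-I)Dv^1\big).
\end{equation}
We bound $g^1$ in $L_q$ by using \eqref{loc1} on a cylinder containing the support of $\zeta$. Then Lemma \ref{block} gives \eqref{loc2}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{meas} (iii)]
Subtract from $v$ its average, so that Lemma \ref{std} (iii) bounds $\|v\|_{L_2(Q_2)}$ by $N\|Dv\|_{L_2(Q_2)}$. Fix $2\le r<p_K<q$ with $1/r-1/q<1/(d+2)$. Finitely many applications of Lemma \ref{local} bound $v$ and $Dv$ in $L_r(Q_{7/4})$, and then $v$ in $L_q(Q_{3/2})$. Repeat the proof of that lemma with $\zeta\in C_0^\infty(Q_{3/2})$ equal to $1$ on $Q_1$. Both $g^1$ and $Dv^1$ are bounded in $L_2\cap L_q\subset L_{p_K,1}$. Now apply Theorem \ref{meas} (ii) to \eqref{split}.
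\end{proof}

The next result shows that only the block limits the integrability of the gradient.

\begin{proposition}\label{interior}
Let $\bar A\in\cA_K$, $2\le q<p_K$, and $\lambda\ge0$. Let $v$ be a weak solution of $\cP_{\bar A}v-\lambda v=0$ in $Q_{2R}\subset\bR^{d+1}$, and put $V=|Dv|+\sqrt\lambda|v|$. Then
$$
(V^q)^{1/q}_{Q_R}\le N(d,m,\delta,K,q)\,(V^2)^{1/2}_{Q_{2R}} .
$$
\end{proposition}

\begin{proof}
The class $\cA_K$ is invariant under parabolic scaling, so we take $R=1$.

First let $\lambda=0$. We prove the estimate with $Q_{9/8}$ on the left. Normalize $v$ so that $\|Dv\|_{L_2(Q_2)}\le1$ and $(v)_{Q_2}=0$; then $\|v\|_{L_2(Q_2)}\le N$. Write $x=(x^*,x')\in\bR^k\times\bR^{d-k}$, and denote cylinders in $(t,x^*)$ by $Q^*_r$.

The coefficients do not depend on $x'$. By difference quotients and Lemma \ref{std} (ii), each derivative $v^j=D^j_{x'}v$ solves the same system, and $v^j$, $Dv^j$ are bounded in $L_2$ on interior cylinders by constants $N_j$. We apply the Sobolev embedding in $x'$ to functions with values in $L_2(Q^*_{5/4})$. It shows that $v$ and $D_{x^*}v$ depend smoothly on $x'$ for $|x'|<5/4$. It also shows that, for $r=2$ and $\tau=5/4$,
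\begin{equation}\label{induct}
\sup_{|x'|<5/4}\big\|\big(|v^j|+|D_{x^*}v^j|\big)(\cdot,\cdot,x')\big\|_{L_r(Q^*_\tau)}\le N_j\quad\text{for all }j .
\end{equation}
For each fixed $x'$, the function $v^j$ solves $\cP_Mv^j=\Div_{x^*}g+f$ in $Q^*_{5/4}$, where $M$ is the block of $\bar A$ and
$$
g_\alpha=-\sum_{\beta>k}\bar A^{\alpha\beta}D_\beta v^j\quad(\alpha\le k),\qquad
f=-\sum_{\alpha>k}\sum_{\beta=1}^d\bar A^{\alpha\beta}D_\beta D_\alpha v^j .
$$
(If $k=d$, there is no $x'$ and $f=g=0$.)

Suppose that \eqref{induct} holds for some $r$ and $\tau$. Let $r\le r_1\le q$ and $1/r-1/r_1<1/(k+2)$. Then $f$ and $g$ are bounded in $L_r(Q^*_\tau)$, so \eqref{loc1} bounds every $v^j$ in $L_{r_1}$ on smaller cylinders. Consequently $g$ is bounded in $L_{r_1}$ there, and \eqref{loc2} bounds $D_{x^*}v^j$ in $L_{r_1}$. Thus \eqref{induct} holds for $r_1$ and any smaller $\tau$. After finitely many steps we reach $r=q$ and $\tau=9/8$. Taking $|j|\le1$ and integrating in $x'$, we get $\|Dv\|_{L_q(Q_{9/8})}\le N$.

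For $\lambda>0$ we use Agmon's device of adding a variable $y\in\bR$. The functions $v_1=v\cos(\sqrt\lambda y)$ and $v_2=v\sin(\sqrt\lambda y)$ solve the system with $\lambda=0$ and coefficients $\operatorname{diag}(\bar A,I)$. These coefficients have the same block, and
$$
|D_{x,y}v_1|^2+|D_{x,y}v_2|^2=|Dv|^2+\lambda|v|^2 .
$$
The cylinder of radius $9/8$ in $\bR^{d+2}$ contains $Q_1\times(-1/2,1/2)$. So the assertion follows from the first case.
\end{proof}

\section{Proof of Theorem \ref{main}}\label{sec5}

Let $D_t^{1/2}$ and $\mathsf H$ be the Fourier multipliers in $t$ with symbols $|\tau|^{1/2}$ and $i\operatorname{sgn}\tau$. The following lemma is due to Kaplan \cite{Ka}; see also \cite{ABES}.

\begin{lemma}\label{kaplan}
Let $\bar A$ satisfy \eqref{ell}, $\lambda>0$, and $f,g,h,D_t^{1/2}h\in L_2(\bR^{d+1})$. Then there is a solution $e$ of $\cP_{\bar A}e-\lambda e=\Div g+f+h_t$ with
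$$
\|De\|_2+\sqrt\lambda\|e\|_2\le N(\delta)\big(\|g\|_2+\lambda^{-1/2}\|f\|_2+\|D_t^{1/2}h\|_2\big).
$$
\end{lemma}

\begin{proof}
On the Hilbert space with squared norm $\|D_t^{1/2}e\|_2^2+\|De\|_2^2+\lambda\|e\|_2^2$, consider the bounded form
$$
\mathsf B(e,v)=\int\big(\mathsf HD_t^{1/2}e\cdot D_t^{1/2}v+\bar ADe\cdot Dv+\lambda e\cdot v\big)\,dx\,dt .
$$
The operator $\mathsf H$ is a skew-symmetric isometry. Hence, for $\theta=\delta^2/2$, the operator $1+\theta\mathsf H$ is an isomorphism of this space, and
$$
\mathsf B(e,(1+\theta\mathsf H)e)\ge\theta\|D_t^{1/2}e\|_2^2+\tfrac\delta2\|De\|_2^2+\lambda\|e\|_2^2 .
$$
The Lax--Milgram lemma gives the result.
\end{proof}

Until the end of Proposition \ref{apriori}, we fix $2<p<q<p_K$ and $\nu=8\delta^{-2}$. We also fix $p_0\in(2,p)$ such that $1/2-1/p_0<1/(d+2)$ and $p_0<p_{K_0}$, where $K_0=2\delta^{-3}$. Note that $A\in\cM^d_{K_0}$. We let $f,g\in L_2\cap L_p$, and let $u\in\cH^1_2(\bR^{d+1})$ solve $\cP_Au-\lambda u=\Div g+f$. Put
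$$
U=|Du|+\sqrt\lambda|u|,\qquad G=|g|+\lambda^{-1/2}|f| .
$$
Constants $N$ depend only on $d,m,\delta,K,p,q,p_0$.

\begin{lemma}\label{decomp}
For each $\ep\in(0,1)$ there are $\gamma>0$ and $L\ge1$, depending only on $\ep$ and the parameters above, with the following property. Suppose that Assumption \ref{assump} $(K,\gamma)$ holds and $\lambda\ge(\nu L/R_0)^2$. Then on every cylinder $Q=Q_r(t_0,x_0)$ there are functions $U_1,U_2\ge0$ such that $U\le U_1+U_2$ and, with $Q'=Q_{\nu r}(t_0,x_0)$,
\begin{align*}
(U_1^q)^{1/q}_Q&\le N(U^2)^{1/2}_{Q'}+N(G^{p_0})^{1/p_0}_{Q'},\\
(U_2^2)^{1/2}_Q&\le\ep(U^2)^{1/2}_{Q'}+N(G^{p_0})^{1/p_0}_{Q'} .
\end{align*}
The constant $N$ does not depend on $\ep$.
\end{lemma}

\begin{proof}
Translate and rescale so that $Q=Q_1$. This replaces $\lambda$ by $\lambda r^2$, which we again call $\lambda$. If $\lambda\ge L^2$, then Lemma \ref{std} (ii) gives
$$
\|U\|_{L_2(Q_1)}\le NL^{-1}\|U\|_{L_2(Q_2)}+N\|G\|_{L_2(Q_2)} .
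$$
We fix $L$ to be a large multiple of $1/\ep$, and in this case take $U_1=0$ and $U_2=U$.

Now suppose that $\lambda<L^2$. Then $\nu r\le R_0$, so Assumption \ref{assump} provides $\bar A$ and $\psi$ for the rescaled cylinder $Q_\nu$. Translating $\bar A$, we may assume $\psi(0)=0$. Constants which depend also on $L$ are denoted by $N_L$. Set
$$
X=\|U\|_{L_2(Q_\nu)}+\|G\|_{L_{p_0}(Q_\nu)},\qquad c=(u)_{Q_\nu} .
$$

\emph{Step 1: estimates in $L_{p_0}$.} We have $\cP_A(u-c)=\Div g+f+\lambda u$, where $|f+\lambda u|\le L(G+U)$. Also $\sqrt\lambda|c|\le NX$. Apply Lemma \ref{std} (iii), and then Lemma \ref{local} with $k=d$ and $K_0$ in place of $K$. This yields
\begin{equation}\label{p0}
\|u-c\|_{L_{p_0}(Q_{\nu/2})}+\|U\|_{L_{p_0}(Q_{\nu/2})}\le N_LX .
\end{equation}
Take $\eta\in C_0^\infty(Q_{\nu/2})$ equal to $1$ on $Q_{\nu/4}$, and put $w=\eta(u-c)$. By \eqref{p0},
$$
w_t-\Delta w+w=\Div g^1+f^1,\qquad\|g^1\|_{p_0}+\|f^1\|_{p_0}\le N_LX .
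$$
The symbols $|\tau|^{1/2}\xi_j/(1+i\tau+|\xi|^2)$ and $|\tau|^{1/2}/(1+i\tau+|\xi|^2)$ satisfy the conditions of the Marcinkiewicz multiplier theorem. Therefore $\|D_t^{1/2}w\|_{p_0}\le N_LX$. For $|t|>\nu^2$, the kernel representation of $D_t^{1/2}$ gives $|D_t^{1/2}w(t,x)|\le N|t|^{-3/2}\int|w(s,x)|\,ds$. We use this bound for $|t|>\nu^2$ and H\"older's inequality for $|t|\le\nu^2$, and obtain
\begin{equation}\label{half}
\|D_t^{1/2}w\|_{L_2(\bR;L_{p_0}(\bR^d))}\le N_LX .
\end{equation}

\emph{Step 2: change of variables.} A tilde will denote composition with the map $(t,y)\mapsto(t,\psi^{-1}(y))$. Put $\omega=(J_\psi)_{Q_\nu}/J_\psi$ and $g_{\psi,i}=D_\alpha\psi_i\,g_\alpha$. The weak formulation of the system gives
$$
-(\tilde\omega\tilde u)_t+\Div(\tilde\omega\tilde A_\psi D\tilde u)-\lambda\tilde\omega\tilde u=\Div(\tilde\omega\tilde g_\psi)+\tilde\omega\tilde f .
$$
Let $R=\delta^{-1}$. The map $(t,x)\mapsto(t,\psi(x))$ sends $Q_1$ into $Q_R$, and its inverse sends $Q_{2R}$ into $Q_{\nu/4}$. Thus $\tilde w=\tilde u-c$ in $Q_{2R}$. Since $\omega$ is independent of $t$, we have
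$$
\cP_{\bar A}\tilde u-\lambda\tilde u=\Div g^2+f^2+h_t\quad\text{in }Q_{2R},
$$
where $h=(\tilde\omega-1)\tilde w$ and
$$
g^2=1_{Q_{2R}}\big((\bar A-\tilde\omega\tilde A_\psi)D\tilde u+\tilde\omega\tilde g_\psi\big),\qquad
f^2=1_{Q_{2R}}\big(\lambda(\tilde\omega-1)\tilde u+\tilde\omega\tilde f\big).
$$
The functions $\omega-1$ and $\bar A(t,\psi(x))-\omega A_\psi$ are bounded by $N$, and their $L_1(Q_\nu)$ norms are at most $N\gamma$. Moreover, $D_t^{1/2}$ commutes with the change of variables and with multiplication by $\omega$, and $D_t^{1/2}w$ vanishes for $x\notin B_\nu$. By H\"older's inequality, \eqref{p0}, and \eqref{half},
$$
\|g^2\|_2+\lambda^{-1/2}\|f^2\|_2+\|D_t^{1/2}h\|_2\le N_L\gamma^{1/2-1/p_0}X+N\|G\|_{L_2(Q_\nu)} .
$$

\emph{Step 3: comparison.} Let $e$ be given by Lemma \ref{kaplan} with the data $g^2,f^2,h$. Then $v=\tilde u-e$ is a weak solution of $\cP_{\bar A}v-\lambda v=0$ in $Q_{2R}$. On $Q_1$ define
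\begin{align*}
U_1(t,x)&=\delta^{-1}\big(|Dv|+\sqrt\lambda|v|\big)(t,\psi(x)),\\
U_2(t,x)&=\delta^{-1}\big(|De|+\sqrt\lambda|e|\big)(t,\psi(x)) .
\end{align*}
Then $U\le U_1+U_2$. If $\gamma$ is small in terms of $\ep$ and $L$, the estimate of $U_2$ follows from Step 2 and Lemma \ref{kaplan}. For such $\gamma$ we also have $\||Dv|+\sqrt\lambda|v|\|_{L_2(Q_{2R})}\le NX$. Proposition \ref{interior} now gives the estimate of $U_1$.
\end{proof}

\begin{proposition}\label{apriori}
There are $\gamma>0$ and $N_0$, depending only on $d,m,\delta,K,p$, such that under Assumption \ref{assump} $(K,\gamma)$ we have $U\in L_p$ and $\|U\|_p\le N\|G\|_p$ whenever $\lambda\ge N_0R_0^{-2}$.
\end{proposition}

\begin{proof}
We use a stopping time argument as in \cite{AM}. Let $\ep\in(0,1)$ and $\kappa\ge1$ be constants to be chosen, and take $\gamma$ and $L$ from Lemma \ref{decomp}. For a cylinder $Q$ put
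$$
\mathsf m(Q)=(U^2)_Q^{1/2}+\ep^{-1}(G^{p_0})_Q^{1/p_0} .
$$
This quantity is continuous in the radius. It tends to zero as the radius tends to infinity, uniformly in the center. Fix $s>0$. For a.e.\ point $Z$ with $U(Z)>s$ there is a largest $r$ with $\mathsf m(Q_r(Z))=s$, and $\mathsf m\le s$ on all larger concentric cylinders. By the Vitali lemma, we can select disjoint cylinders $Q^i$ of this kind whose fivefold enlargements $\hat Q^i$ cover $\{U>s\}$ up to a null set.

Lemma \ref{decomp} on $\hat Q^i$ gives $(U_1^q)_{\hat Q^i}\le Ns^q$ and $(U_2^2)_{\hat Q^i}\le N\ep^2s^2$. At a point where $U>\kappa s$, either $U\le2U_2$, or $U\le2U_1$ and $U_1>\kappa s/2$. Hence
$$
\int_{\hat Q^i\cap\{U>\kappa s\}}U^2\le N(\ep^2+\kappa^{2-q})s^2|Q^i| .
$$
One of the two terms in $\mathsf m(Q^i)$ is at least $s/2$, so
$$
|Q^i|\le Ns^{-2}\int_{Q^i\cap\{U>s/4\}}U^2+N(\ep s)^{-p_0}\int_{Q^i\cap\{G>\ep s/4\}}G^{p_0} .
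$$
Summing over $i$, we get
$$
\int_{\{U>\kappa s\}}U^2\le N(\ep^2+\kappa^{2-q})\Big(\int_{\{U>s/4\}}U^2+\ep^{-p_0}s^{2-p_0}\int_{\{G>\ep s/4\}}G^{p_0}\Big).
$$
Multiply by $s^{p-3}$ and integrate over $(0,S/\kappa)$. The finite quantity $X_S=\int U^2\min(U,S)^{p-2}$ then satisfies
$$
X_S\le N(\ep^2\kappa^{p-2}+\kappa^{p-q})\big(X_S+\ep^{-p}\|G\|_p^p\big).
$$
Choose $\kappa$ large, and then $\ep$ small, so that the first factor is at most $1/2$. Letting $S\to\infty$ completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
First let $\cP=\cP_A$. We take $\gamma$ and $\lambda_0$ suitable for the exponent $\max(p,p')$, both for the system and for its adjoint. For $f,g\in L_2\cap L_p$ on $\bR^{d+1}$, the $\cH^1_2$ solution satisfies
\begin{equation}\label{UG}
\|Du\|_p+\sqrt\lambda\|u\|_p\le N\big(\|g\|_p+\lambda^{-1/2}\|f\|_p\big).
\end{equation}
This is Proposition \ref{apriori} if $p>2$ and Lemma \ref{std} if $p=2$. If $p<2$, it follows from \eqref{dual} and the estimate for the adjoint system. By density, for all $f,g\in L_p$ there is a solution in $\cH^1_p$ satisfying \eqref{UG}. For $T<\infty$, we extend the data by zero and restrict the solution.

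To prove uniqueness, let $u\in\cH^1_p(\bR^{d+1}_T)$ solve the homogeneous system, and let $f^*\in C_0^\infty(\bR^{d+1}_T)$. The solution $u^*$ of the adjoint system with right-hand side $f^*$ belongs to $\cH^1_2\cap\cH^1_{p'}$. By Lemma \ref{std} (i), it vanishes for $t>T'$, for some $T'<T$. We may therefore use $u^*$ as a test function, which gives $\int u\cdot f^*=0$. Hence $u=0$.

The lower order terms contribute $B^\alpha u$ to $g_\alpha$ and $\hat B^\alpha D_\alpha u+Cu$ to $f$. For $\lambda\ge1$, their contribution to the right-hand side of \eqref{UG} is at most
$$
N\Lambda\lambda^{-1/2}\big(\|Du\|_p+\sqrt\lambda\|u\|_p\big).
$$
After increasing $\lambda_0$, existence, uniqueness, and \eqref{UG} for $\cP$ follow from the contraction principle. The bound for $u_t$ in \eqref{mainest} is read off from the system.
\end{proof}

\section{Optimality and equations in one space dimension}\label{sec6}

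We use the following result of Dong and Li \cite[Theorem 2.2 (ii)]{DL}. For each $K>1$ there are a measurable function $a:\bR^2\to[K^{-1},K]$ and functions $\phi_j\in C_0^\infty((-1,0)\times(-1,1))$ such that, with $p=p_K$,
\begin{equation}\label{example}
\sup_j\big(\|\phi_j\|_\infty+\|D_x\phi_j\|_\infty+\|D_t\phi_j-aD_x^2\phi_j\|_p\big)<\infty,\qquad\|D_x^2\phi_j\|_p\to\infty .
\end{equation}

\begin{proof}[Proof of Theorem \ref{sharp}]
Let $p\ge p_K$. Then $p=p_{K'}$ with $K'=p/(p-2)\in(1,K]$. Take $a$ and $\phi_j$ corresponding to $K'$. Put $A^{11}=a(t,x_1)I$, $A^{\alpha\alpha}=I$ for $\alpha\ge2$, and $A^{\alpha\beta}=0$ for $\alpha\ne\beta$. Fix a nonzero $\chi\in C_0^\infty(\bR^{d-1};\bR^m)$, which is a constant vector if $d=1$. The functions $u_j=D_1\phi_j(t,x_1)\chi(x')$ satisfy
$$
\cP_Au_j-\lambda u_j=D_1\big((aD_1^2\phi_j-D_t\phi_j)\chi\big)+D_1\phi_j\,(\Delta_{x'}\chi-\lambda\chi).
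$$
By \eqref{example}, the data are bounded in $L_p$ while $\|Du_j\|_p\to\infty$. So \eqref{mainest} fails.

Let $p\le p_K'$, and let $A$ be the matrix just constructed for the exponent $p'$. Suppose that the conclusion of Theorem \ref{main} held with exponent $p$ for the coefficients $A(-t,x)$. By duality, we would get a bound for $\|Du_j\|_{p'}$, which is a contradiction.
\end{proof}

The same paper \cite[Corollary 2.3]{DL} contains a weak solution whose gradient is not locally in $L_{p_K}$. Thus the weak space in Theorem \ref{meas} (iii) cannot be replaced by $L_{p_K}$.

We conclude with the non-divergence form equation studied in \cite{Kr16,DL}.

\begin{corollary}
Let $a(t,x)$ be a measurable function on $\bR^2$ with values in $[K^{-1},K]$, let $\lambda>0$, and let $p$ satisfy \eqref{range}. For every $f\in L_p(\bR^2)$ there is a unique $u\in W^{1,2}_p(\bR^2)$ such that $-u_t+au_{xx}-\lambda u=f$. Moreover,
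$$
\|u_{xx}\|_p\le\Big(\frac1K-\Big|1-\frac2p\Big|\Big)^{-1}\|f\|_p .
$$
\end{corollary}

\begin{proof}
If $u\in C_0^\infty$, then $v=u_x$ solves $-v_t+(av_x)_x-\lambda v=f_x$, and the estimate is Theorem \ref{meas} (i). By density it holds for all $u\in W^{1,2}_p$. Since $-u_t+u_{xx}-\lambda u=f+(1-a)u_{xx}$, the estimate for the heat equation bounds the full $W^{1,2}_p$ norm of $u$. These bounds are uniform for the coefficients $\theta a+1-\theta$, $\theta\in[0,1]$, so the method of continuity applies.
\end{proof}

By \cite[Theorems 2.2 and 2.4]{DL}, the $W^{1,2}_p$ estimate fails in general at $p=2K/(K\pm1)$. Hence these two numbers are the exact endpoints of the solvability interval.

\end{document}
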